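\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\BSpin}{B\mathrm{Spin}}
\newcommand{\MSpin}{M\mathrm{Spin}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Quaternionic toric manifolds and spin bordism]{Quaternionic toric manifolds and non-abelian symmetry in spin bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

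\begin{abstract}
By theorems of Lawson--Yau and Hitchin, the $\alpha$-invariant of a closed connected spin manifold with a non-trivial $\Sp(1)$-action is zero. We prove the converse up to bordism: in dimension at least two, every spin bordism class with $\alpha=0$ contains a simply connected manifold with an effective $\SO(3)$-action. This is the integral form of a rational theorem of Atiyah and Hirzebruch, and it strengthens Stolz's theorem that these classes contain manifolds of positive scalar curvature. Our generators come from multiplying quaternionic coordinates on both sides. They are quaternionic toric manifolds at the odd primes, and bundles of quaternionic projective spaces with structure group $\mathrm{Aut}(\HH)$ at the prime $2$.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Index theory restricts the symmetry of spin manifolds. Atiyah and Hirzebruch \cite{AH} proved that the $\widehat A$-genus of a closed connected spin manifold with a non-trivial circle action vanishes. They also proved a rational converse: if $\widehat A(M)=0$, then \emph{a non-zero multiple} of $M$ is spin bordant to a manifold with a non-trivial circle action on each component.

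For non-abelian groups there is a finer obstruction. Let $\Omega_*$ be the spin bordism ring and $\alpha:\Omega_*\to\pi_*(ko)$ the Atiyah--Bott--Shapiro homomorphism. It equals $\widehat A$ in dimension $8k$ and $\widehat A/2$ in dimension $8k+4$, takes values in $\Z/2$ in dimensions $8k+1$ and $8k+2$, and is zero otherwise. Lawson and Yau \cite{LY} showed that a closed connected manifold with a non-trivial action of $\Sp(1)=S^3$ has a metric of positive scalar curvature. If it is spin, then $\alpha$ vanishes on it by Hitchin's theorem \cite{Hi}.

These results leave open whether $\alpha$ is the \emph{only} spin bordism obstruction to a non-abelian action. The rational statement does not decide this, since $\Omega_*$ has a large amount of $2$-torsion and an action might also force congruences between characteristic numbers. The analogous question for positive scalar curvature was settled by Stolz \cite{St}, and $\ker\alpha$ is known to consist of total spaces of $\HP^2$-bundles with structure group $\mathrm{PSp}(3)$ \cite{St,KS}. This structure group preserves a metric on the fibre, but it commutes with no non-trivial action on it. So these bundles come with curvature, and not with symmetry.

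In this paper we answer the question. Manifolds and actions are smooth.

\begin{theorem}\label{main}
For a closed spin manifold $M$ of dimension $n\geq 2$ the following are equivalent:
\begin{enumerate}
\item $\alpha(M)=0$;
\item $M$ is spin bordant to a manifold with an $\Sp(1)$-action that is non-trivial on each component;
\item $M$ is spin bordant to a connected, simply connected manifold with an effective action of $\SO(3)$.
\end{enumerate}
\end{theorem}

\noindent As a consequence, no multiple is needed in the theorem of Atiyah and Hirzebruch.

\begin{corollary}\label{circle}
A closed spin manifold $M$ of positive dimension is spin bordant to a manifold with a non-trivial circle action on each component if and only if $\widehat A(M)=0$.
\end{corollary}

Our starting point is the quaternionic Delzant construction of Gentili, Gori and Sarfatti \cite{GGS}. Its key idea is that a quaternionic coordinate can be multiplied by one unit quaternion on the left and by one on the right. They use some of these positions to form a quotient, and the free ones give an action on the quotient. We use this idea in two ways. First, we consider the manifolds $Y_{n,b}$ associated with a simplex cut along one face. Second, on $\HP^{2m}$ we use the free positions for a \emph{structure group} and not for an action. This structure group is $\mathrm{Aut}(\HH)=\SO(3)$. It commutes with the real matrices, so every associated bundle has a fibrewise action of $\SO(2m+1)$. We call the total spaces of these bundles, for $m\geq1$ and over closed spin manifolds, \emph{twisted projective spaces}.

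\begin{theorem}\label{generators}
The group $\ker\alpha$ is generated by twisted projective spaces and by products of the manifolds $Y_{n,b}$ with closed spin manifolds. The former suffice after localization at $2$, and the latter suffice after inverting $2$.
\end{theorem}

Away from $2$ this is a computation with Milnor numbers of a familiar kind; compare \cite{KS}, and the toric generators of complex bordism in \cite{BR}. The main content is at the prime $2$. There we follow the scheme invented by Stolz \cite{St}: one studies a bundle transfer on homology and on $Q_0$-homology, splits it over the Steenrod algebra, and applies the Adams spectral sequence. The new point is that the small structure group $\SO(3)$ is enough, provided the dimension of the fibre is allowed to grow. We do not use the theorem of Stolz itself.

Section \ref{view} contains the bordism preliminaries. In Section \ref{poly} we construct the $Y_{n,b}$ and treat the odd primes. Section \ref{twist} computes characteristic numbers of twisted projective spaces, and Section \ref{two} treats the prime $2$. In the last section we prove the results above and give some examples.

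\section{The bordism viewpoint}\label{view}

\noindent We first single out a class of actions that can be joined to one another.

\begin{definition}
An action of $\SO(3)$ on a closed spin manifold is \emph{admissible} if every component contains
\begin{enumerate}
\item a free orbit;
\item a fixed point of $\SO(2)$ whose tangent representation is the sum of four copies of the standard representation $\R^2$ and a trivial representation.
\end{enumerate}
We write $\cS_*\subseteq\Omega_*$ for the ideal of classes of (possibly empty) manifolds with an admissible action.
\end{definition}

\begin{example}\label{basic}
Let $\SO(3)$ act by real matrices on the first three homogeneous coordinates of $\HP^r$, $r\geq2$. Put $q=(i,2j,3k,0,\ldots,0)$ and suppose $Aq=qh$ with $h\in\Sp(1)$. Then $A$ preserves the real Gram matrix $\mathrm{diag}(1,4,9)$ of the three coordinates, so it is diagonal. All its diagonal entries equal $h$, hence $A=1$. The point $[0:0:1:0:\cdots:0]$ satisfies (2), because $\SO(2)$ acts on the first two coordinates as on $\R^2\otimes_\R\HH$. Thus the action is admissible.
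\end{example}

\begin{proposition}\label{connected}
Every non-zero class in $\cS_n$ contains a connected, simply connected manifold with an effective action of $\SO(3)$.
\end{proposition}

\begin{proof}
Let $M$ be an admissible representative; note that $n\geq8$. At a point as in (2) the loop $\SO(2)\to\SO(T_xM)$ is contractible. Hence the action of $\SO(3)$ lifts to the spin structure. On a tube $\SO(3)\times D^{n-3}$ around a free orbit, the spin structure is therefore the one given by an invariant framing. So we can join the components of $M$ by equivariant handles $\SO(3)\times D^1\times D^{n-3}$, and the trace is a spin bordism.

Now let $M$ be connected, and let $U$ be the union of the free orbits. The complement of $U$ has codimension at least two. Indeed, a stratum of codimension one would have isotropy $\Z/2$ acting on the slice by a reflection, and this would reverse the orientation of $M$. Thus $\pi_1(M)$ is normally generated by finitely many loops in $U$. We may assume that they project to disjoint embedded circles in the oriented manifold $U/\SO(3)$. Each has an invariant neighbourhood $\SO(3)\times S^1\times D^{n-4}$ in which the loop is $\{1\}\times S^1\times\{0\}$. After twisting the last factor by a loop in $\SO(n-4)$ if necessary, the spin structure extends over the handle $\SO(3)\times D^2\times D^{n-4}$. Since $n-4\geq4$, van Kampen's theorem shows that these surgeries kill $\pi_1(M)$.
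\end{proof}

We denote by $s_n$ the $n$-th power sum in the Pontryagin roots, so that $s_1=p_1$ and $s_2=p_1^2-2p_2$. We use the following classical results.

\begin{enumerate}
\item[(A)] (Milnor, Novikov; see \cite{Sto}.) The ring $\Omega_*[\frac12]$ is polynomial over $\Z[\frac12]$, with one generator in each dimension $4n$, $n\geq1$. A class $x\in\Omega_{4n}$ can be taken as a generator if and only if $s_n(x)$ is, up to sign and a power of $2$, equal to $p$ when $2n+1$ is a power of a prime $p$, and to $1$ otherwise.
\item[(B)] (Anderson, Brown, Peterson \cite{ABP}.) Localized at $2$, the spectrum $\MSpin$ is a wedge of finite type of spectra $\Sigma^{8k}ko$, $\Sigma^{8k}ko\langle2\rangle$ and $\Sigma^lH\F$. The map $D:\MSpin\to ko$ inducing $\alpha$ is the projection onto the bottom summand.
\item[(C)] (Thomas \cite{Th}.) The ring $H^*(\BSpin;\F)$ is polynomial on the classes $w_n$ with $n\geq4$, $n\neq2^k+1$. If $n$ is a power of $2$, including $n=1$, there is $q_n\in H^{4n}(\BSpin;\Z)$ such that $p_n-2q_n$ is rationally decomposable.
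\end{enumerate}

\section{From polytopes to generators}\label{poly}

\noindent Let $n\geq2$, $1\leq b\leq n$ and $r=n-b$. Consider the free action of $\Sp(1)^2$ on $S^{4r+3}\times S^{4b+3}\subset\HH^{r+1}\times(\HH\oplus\HH^b)$ given by
$$(h_1,h_2)\cdot(z;\,q_0,\,q)=(zh_1^{-1};\ h_1q_0h_2^{-1},\ qh_2^{-1}),$$
and let $Y_{n,b}$ be the quotient. It is an $\HP^b$-bundle over $\HP^r$, so it is $3$-connected and in particular spin. We have $Y_{n,n}=\HP^n$. For $b<n$ we obtain the blow-up of $\HP^n$ along $\HP^{b-1}$. This is the construction of \cite[Section 4]{GGS} for an $n$-simplex cut along a face of dimension $b-1$, with the level set of the tri-moment map replaced by a product of spheres.

If $b\geq3$ or $r\geq2$, let $\SO(3)$ act by real matrices on three coordinates of $q$ or of $z$. The argument of Example \ref{basic} shows that this action is admissible. Together with that example, this gives
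\begin{equation}\label{Yadm}
[Y_{n,b}]\in\cS_{4n}\quad\text{for }(n,b)\neq(2,1),(3,2).
\end{equation}

\begin{proposition}\label{milnor}
For a suitable orientation,
$$s_n(Y_{n,b})=-2\sum_{i=0}^{b-1}\left(\binom{2n}{2i}-1\right).$$
In particular $s_n(\HP^n)=2n+2-4^n$.
\end{proposition}

\begin{proof}
Let $x,y$ be the standard weights of the two factors of $\Sp(1)^2$. The cohomology of $Y_{n,b}$ is generated by $u=x^2$ and $v=y^2$. The relations are the Euler classes of the two spheres, $u^{r+1}=0$ and $(v-u)v^b=0$. Hence $u^iv^{n-i}$ equals the top generator $u^rv^b$ for $i\leq r$, and vanishes for $i>r$.

Stably, the tangent bundle is associated with the representation $\HH^{r+1}\oplus\HH\oplus\HH^b$ minus the adjoint representation. Since $u^n=0$, its class $s_n$ is
$$(y+x)^{2n}+(y-x)^{2n}+2b\,y^{2n}-(2y)^{2n}.$$
This evaluates to $2\sum_{i=0}^{r}\binom{2n}{2i}+2b-4^n$. Now use $4^n=2\sum_{i=0}^n\binom{2n}{2i}$.
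\end{proof}

\begin{lemma}\label{gcd}
Let $n\geq2$, and let $d_n$ be the greatest common divisor of the numbers $\binom{2n}{2i}-1$, $0<i<n$. An odd prime $p$ divides $d_n$ if and only if $2n+1$ is a power of $p$, and $p^2$ never divides $d_n$.
\end{lemma}

\begin{proof}
If $2n+1=p^{k+1}$ and $j\leq 2n$ is even, then
\begin{equation}\label{prod}
\binom{2n}{j}=\prod_{l=1}^{j}\Big(1-\frac{p^{k+1}}{l}\Big)\equiv1\pmod p.
\end{equation}
Conversely, suppose $p\mid d_n$, and let $p^k\leq2n<p^{k+1}$. If $k=0$, the identity $\binom{2n}{2}-1=(2n+1)(n-1)$ shows that $2n+1=p$ and $p^2\nmid d_n$.

Let $k\geq1$. By Lucas' theorem for $j=(p-1)p^i$, $i<k$, the lowest $k$ digits of $2n$ in base $p$ equal $p-1$. If $c$ is the leading digit and $j=p^k+1$, then $\binom{2n}{j}\equiv-c$. So $c=p-1$ and $2n+1=p^{k+1}$. For this $j$ the product in \eqref{prod} is $1-p$ modulo $p^2$, so $p^2\nmid d_n$.
\end{proof}

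\begin{theorem}\label{odd}
The ideal $\ker\alpha\otimes\Z[\frac12]$ is generated by the classes $[Y_{n,b}]$ with $(n,b)\neq(2,1),(3,2)$.
\end{theorem}

\begin{proof}
These classes lie in $\ker\alpha$ by \eqref{Yadm} and \cite{LY,Hi}. For $n\geq4$, Proposition \ref{milnor} gives an integral combination $x_n$ of the $[Y_{n,b}]$ with $s_n(x_n)=2d_n$. Let $x_1,x_2,x_3$ be the classes of the $K3$ surface, of $\HP^2$ and of $\HP^3$; their numbers $s_n$ are $-48$, $-10$ and $-56$. By (A) and Lemma \ref{gcd}, $\Omega_*[\frac12]=\Z[\frac12][x_1,x_2,\ldots]$. Since $\widehat A(x_1)\neq0$, the kernel of $\alpha$ is the ideal $(x_2,x_3,\ldots)$.
\end{proof}

\section{Twisted projective spaces}\label{twist}

\noindent Let $m\geq1$. The group $\SO(4)=(\Sp(1)\times\Sp(1))/\{\pm1\}$ acts on $S^{8m+3}\subset\HH^{2m+1}$ by
$$(g,h)\cdot(q_0,\ldots,q_{2m})=(gq_0h^{-1},\ldots,gq_{2m}h^{-1}).$$
Dividing by the second factor, we get an action of $G=\Sp(1)/\{\pm1\}\cong\SO(3)$ on $\HP^{2m}$. It commutes with the real matrices. So for a principal $G$-bundle $P\to B$, the action of Example \ref{basic} is defined fibrewise on $P\times_G\HP^{2m}$.

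Let $\pi:E_m\to BG$ be the universal such bundle, and let $\xi$ be the universal $4$-plane bundle over $B\SO(4)$. Then $E_m$ is the sphere bundle of $(2m+1)\xi$, and
$$H^*(E_m;\F)=\F[w_2,w_3,w_4]/(w_4^{2m+1}),\qquad w_i=w_i(\xi).$$
The adjoint bundles $\Lambda^+$ and $\Lambda^-$ of the two factors both have total Stiefel--Whitney class $1+w_2+w_3$. Thus $w_2$ and $w_3$ come from $BG$, and integration along the fibre $\pi_!$ takes the coefficient of $w_4^{2m}$. The vertical tangent bundle $T$ satisfies
\begin{equation}\label{vertical}
T\oplus\Lambda^-\oplus\R\cong(2m+1)\xi.
\end{equation}
In particular $w_2(T)=0$, and $T$ has a unique spin structure.

If $B$ is a closed spin manifold, the twisted projective space $P\times_G\HP^{2m}$ is therefore spin, and its class lies in $\cS_*$. The fibrewise Pontryagin--Thom construction gives a map of spectra
$$t_m:\Sigma^{8m}BG_+\longrightarrow\MSpin,\qquad t_m^*(c)=\pi_!\big(c(-T)\big).$$
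Here $c$ is a characteristic class, and we identify the (co)homology of $\MSpin$ with that of $\BSpin$ by the Thom isomorphism. Put $W=\bigvee_{m\geq1}\Sigma^{8m}BG_+$. The maps $t_m$ and the product of $\MSpin$ define
$$t:\MSpin\wedge W\longrightarrow\MSpin.$$
On homotopy groups $t$ sends $[B,P]$ to $[P\times_G\HP^{2m}]$; see \cite{St} for this description of bundle transfers. We now show that the maps $t_m$ reach almost all generators of the homology ring of $\MSpin$.

\subsection{Stiefel--Whitney numbers}
By (C), $H_*(\BSpin;\F)$ is a sub-Hopf algebra of the polynomial algebra $H_*(BO;\F)$. By Borel's structure theorem \cite{MM} it is itself polynomial. Its Poincar\'e series shows that it has exactly one generator in each degree $n\geq4$ with $n\neq2^k+1$.

\begin{proposition}\label{SW}
Let $n\geq8$ be not of the form $2^k\pm1$. Then for some $m\geq1$ the image of $(t_m)_*$ contains an indecomposable element of $H_n(\MSpin;\F)$.
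\end{proposition}

\begin{proof}
Primitive cohomology classes vanish on decomposables, and satisfy $c(-T)=c(T)$ modulo $2$. So it suffices to find $m\geq1$ and a primitive $c\in H^n(\BSpin;\F)$ such that $w_4^{2m}$ occurs in $c(T)$.

Let $\sigma_n$ be the $n$-th power sum in the Stiefel--Whitney roots. It is primitive, and by \eqref{vertical} the difference $\sigma_n(T)-\sigma_n(\xi)$ lies in $\F[w_2,w_3]$. Newton's formula reads
$$\sum_{n\geq1}\sigma_n(\xi)=\frac{w_3}{1+w_2+w_3+w_4}.$$
Hence, for $n=2\nu+3$ and $a+2e=\nu$,
\begin{equation}\label{coefficient}
\text{the coefficient of $w_3w_2^aw_4^e$ in $\sigma_n(\xi)$ is }\binom{a+e}{e}.
\end{equation}
We distinguish four cases.

\emph{Case 1: $n$ is odd.} Write $n=2\nu+3$. Since $n\neq2^k\pm1$, the number $\lfloor\nu/2\rfloor$ is not of the form $2^l-1$, $l\geq0$. So for some $i\geq2$ the binary expansion of $\nu$ contains $2^i$ but not $2^{i-1}$. Take $e=2^{i-1}$ and $a=\nu-2^i$. These numbers have no binary digit in common, so the coefficient \eqref{coefficient} is odd. We take $c=\sigma_n$ and $2m=e$.

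\emph{Case 2: $n=2^jr$ with $j\geq1$, where $r>1$ is odd and not of the form $2^k+1$.} The class $\sigma_r(\xi)$ involves some power $w_4^e$ with $e\geq1$. If $r\neq2^k-1$ this is Case 1. If $r=2^k-1$, then $k\geq3$ and we use \eqref{coefficient} with $e=1$ and $a=2^{k-1}-4$. Since $\sigma_n=\sigma_r^{2^j}$, we take $c=\sigma_n$ and $2m=2^je$.

\emph{Case 3: $n=2^jr$ with $j\geq1$ and $r=2^k+1$, $k\geq1$.} On $\BSpin$ we have $\sigma_3=0$ and $\Sq^{2^l}\sigma_{2^l+1}=\sigma_{2^{l+1}+1}$ for $l\geq1$, so $\sigma_r=0$. Let $\tau$ be the second elementary symmetric function of the $r$-th powers of the roots. Then
$$\tau(V\oplus V')=\tau(V)+\sigma_r(V)\sigma_r(V')+\tau(V'),$$
so $\tau$ is primitive on $\BSpin$. The bundle $\xi\oplus\Lambda^-$ is spin, so $\sigma_r(\xi)=\sigma_r(\Lambda^-)\in\F[w_2,w_3]$. By \eqref{vertical}, $\tau(T)-\tau(\xi)$ also lies in $\F[w_2,w_3]$.

Specialize the four roots of $\xi$ to $z,z,z+a,z+a$. This gives $w_2=a^2$, $w_3=0$, $w_4=z^4+a^2z^2$ and
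$$\tau(\xi)=z^{2r}+(z+a)^{2r}=a^2z^{2^{k+1}}+a^{2^{k+1}}z^2+a^{2r}.$$
The only monomial of degree $2r$ that can produce the first term is $w_2w_4^{2^{k-1}}$, so this monomial occurs in $\tau(\xi)$. We take $c=\tau^{2^{j-1}}$ and $2m=2^{j+k-2}$. The latter number is even because $n\neq6$.

\emph{Case 4: $n$ is a power of $2$.} The fourth Stiefel--Whitney class is primitive on $\BSpin$, and $w_4(T)-w_4(\xi)$ is a multiple of $w_2^2$. We take for $c$ its $(n/4)$-th power, and $2m=n/4$.
\end{proof}

\subsection{Pontryagin numbers}
Let $R$ be the ring $H_*(\MSpin;\Z_{(2)})$ modulo torsion.

\begin{proposition}\label{pont}
We have $R=\Z_{(2)}[z_1,z_2,\ldots]$ with $\deg z_n=4n$, where each $z_n$ with $n\geq2$ lies in the image of some $(t_m)_*$.
\end{proposition}

\begin{proof}
We first find classes $z_n$ such that $s_n(z_n)$ is twice an odd number if $n$ is a power of $2$, and is odd otherwise. Let $z_1$ come from a generator of $\pi_4(\BSpin)$, on which $p_1=\pm2$. If $n\geq2$ is a power of $2$, let $z_n$ be the image of the bottom cell under $t_{n/2}$. This is the class of $\HP^n$, and $2n+2-4^n\equiv2\pmod4$.

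Let $n$ be not a power of $2$, and restrict $\pi$ to $B\SO(2)=\CP^\infty$. The structure group of $\xi$ reduces to $\mathrm U(2)$. Let $x,y$ be its Chern roots. Then $c_1=x+y$ generates the cohomology of the base, and $\pi_!$ takes, up to sign, the coefficient of $c_2^{2m}$. By \eqref{vertical},
\begin{equation}\label{snT}
s_n(T)=(2m+1)(x^{2n}+y^{2n})-(c_1^2-4c_2)^n.
\end{equation}
Modulo $2$ this is $(x^n+y^n)^2+c_1^{2n}$. Since $n$ is not a power of $2$, we have $x^n+y^n\not\equiv c_1^n$. So some monomial $c_1^{n-2m}c_2^m$ with $m\geq1$ has an odd coefficient in $x^n+y^n$. For this $m$ the class $z_n=(t_m)_*[\CP^{2n-4m}]$ has odd $s_n$.

It remains to see that the monomials $z_I$, for $I$ a partition of $n$, form a basis of $R_{4n}$. Let $e(I)$ be the number of parts of $I$ that are powers of $2$, and put $e=\sum_Ie(I)$. The monomial symmetric functions in the Pontryagin roots pair triangularly with the $z_I$, with diagonal entries $\prod_{i\in I}s_i(z_i)$. They span the same lattice as the monomials $p_I$. Hence $\det\langle p_I,z_{I'}\rangle$ is $2^e$ times a unit.

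Let $q_i$ be as in (C) if $i$ is a power of $2$, and $q_i=p_i$ otherwise. Rationally, $p_I$ equals $2^{e(I)}q_I$ plus monomials with more factors. So $\det\langle q_I,z_{I'}\rangle$ is a unit. The $q_I$ are integral classes, and their number is the rank of $R_{4n}$. Therefore the $z_I$ form a basis.
\end{proof}

\section{The prime two}\label{two}

\noindent In this section spectra are localized at $2$ and (co)homology has coefficients in $\F$. Modules are graded, bounded below and of finite type. Let $\A$ be the Steenrod algebra and $\A_1$ the subalgebra generated by $\Sq^1$ and $\Sq^2$. The elements $Q_0=\Sq^1$ and $Q_1=\Sq^1\Sq^2+\Sq^2\Sq^1$ have square zero, so a module has a $Q_0$- and a $Q_1$-homology. Put
$$J=\Sigma^2\A_1/\A_1\Sq^3,\qquad K=\A\otimes_{\A_1}\F=H^*(ko),\qquad L=\A\otimes_{\A_1}J=H^*(ko\langle2\rangle).$$
The module $J$ has dimension one in each of the degrees $2,\ldots,6$. We need four known facts.
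\begin{enumerate}
\item[(D1)] An $\A_1$-module with no $Q_0$- and no $Q_1$-homology is free \cite{AM}.
\item[(D2)] A free submodule of an $\A$-module is a direct summand \cite{AM}.
\item[(D3)] $J\otimes J$ is the sum of $\Sigma^8\F$ and a free $\A_1$-module \cite{AP}.
\item[(D4)] A free summand in the cohomology of a connective spectrum of finite type is realized by a wedge summand which is a wedge of suspensions of $H\F$ \cite{Ma}.
\end{enumerate}

\begin{definition}
An $\A$-module is \emph{standard} if it is a direct sum of modules $\Sigma^{8k}K$, modules $\Sigma^{8k}L$ and a free module.
\end{definition}

\noindent By (B) the module $H^*(\MSpin)$ is standard. The next three lemmas are the versions we need of steps in \cite{St}; we include their proofs.

\begin{lemma}\label{standard}
The module $H^*(\MSpin\wedge W)$ is standard.
\end{lemma}

\begin{proof}
In $H^*(BG)=\F[w_2,w_3]$ the classes $w_2,w_3,w_2^2,w_2w_3,w_3^2$ span a copy of $J$, and multiplication by $w_2^4$ is $\A_1$-linear. This gives a submodule $\bigoplus_{k\geq0}\Sigma^{8k}(\F\oplus J)$. We have
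$$Q_0(w_2^aw_3^b)=a\,w_2^{a-1}w_3^{b+1},\qquad Q_1(w_2^aw_3^b)=(a+b)\,w_2^aw_3^{b+1}.$$
So both homologies of $H^*(BG)$ are $\F[w_2^2]$, and the inclusion of the submodule is an isomorphism on them. By (D1) the quotient is free. Thus $H^*(W)$ is a sum of $\A_1$-modules $\Sigma^{8k}\F$, $\Sigma^{8k}J$ and free ones. The claim follows from (B), (D3) and the isomorphism $(\A\otimes_{\A_1}N)\otimes H^*(W)\cong\A\otimes_{\A_1}(N\otimes H^*(W))$.
\end{proof}

\begin{lemma}\label{split}
Let $\varphi:P\to P'$ be an injective map of standard modules which is also injective on $Q_0$-homology. Then $\varphi$ has an $\A$-linear left inverse.
\end{lemma}

\begin{proof}
Call \emph{distinguished} the generator of $\Sigma^{8k}K$, in degree $8k$, and the image under $\Sq^2$ of the generator of $\Sigma^{8k}L$, in degree $8k+4$. These elements are killed by $Q_0$ and $Q_1$, and they span the lowest $Q_0$-homology group of their summand.

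We claim that any element of higher degree killed by $Q_0$ and $Q_1$ is a $Q_0$-boundary. The dual of $K$ is $\F[\zeta_1^4,\zeta_2^2,\zeta_3,\ldots]$, with $Q_0\zeta_i=\zeta_{i-1}^2$ and $Q_1\zeta_i=\zeta_{i-2}^4$. Its $Q_0$-homology is $\F[\zeta_1^4]$. For $i\geq1$ we have $\zeta_1^{4i}=Q_1(\zeta_1^{4i-4}\zeta_3)$, so every $Q_1$-cycle of $K$ vanishes on $\zeta_1^{4i}$. This proves the claim for $K$. The module $J$ extends to an $\A$-module, as a subquotient of $H^*(BG)$, so $L\cong K\otimes J$. The $Q_0$-homology of its dual is spanned by the classes $\zeta_1^{4i}\otimes e$, where $e$ is dual to the class of degree $4$ in $J$. Since $Q_1e=0$, the same argument applies.

It follows that $\varphi$ maps the span of the distinguished classes in the $Q_0$-homology of $P$ injectively into the corresponding span for $P'$. Write $P=P_0\oplus F$, where $F$ is the free summand. By linear algebra there is a projection $\rho:P'\to P''$ onto a sum of some of the non-free summands, such that $\rho\varphi$ is an isomorphism between the spans of the distinguished classes. The degree of a distinguished element determines the type of its summand, so $P''\cong P_0$.

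Modulo the augmentation ideal of $\A$, the map $\rho\varphi:P_0\to P''$ has the same matrix on generators as it has on distinguished classes. So it is onto, and hence an isomorphism. Therefore $P'=\varphi(P_0)\oplus\ker\rho$. The free module $F$ injects into $P'/\varphi(P_0)$, and this injection splits by (D2).
\end{proof}

\begin{lemma}\label{collapse}
If $X$ is a connective spectrum of finite type and $H^*(X)$ is standard, then the Adams spectral sequence of $X$ collapses.
\end{lemma}

\begin{proof}
By (D4) we may assume that there is no free summand. The $E_2$-term is then a sum of those of $ko$ and $ko\langle2\rangle$, shifted by multiples of $8$. So it is concentrated in stems congruent to $0,1,2,4$ modulo $8$. Multiplication by $h_1$ maps stem $8k$ onto stem $8k+1$, and maps stem $8k+1$ injectively to stem $8k+2$.

Suppose $E_r=E_2$. The differential $d_r$ vanishes on stems $8k$ and $8k+4$, because its target is zero. It then vanishes on stem $8k+1$ by $h_1$-linearity. If $x$ is in stem $8k+2$, then $h_1x=0$, so $h_1d_rx=0$ and $d_rx=0$.
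\end{proof}

\begin{theorem}\label{attwo}
The group $\ker\alpha\otimes\Z_{(2)}$ is generated over $\Z_{(2)}$ by twisted projective spaces.
\end{theorem}

\begin{proof}
Let $\iota:ko\to\MSpin$ be a right inverse of $D$, given by (B), and consider
$$f=(\iota,t):X=ko\vee(\MSpin\wedge W)\longrightarrow\MSpin.$$
The module $H^*(ko)$ is generated in degree $0$, and $H^0(\MSpin\wedge W)=0$. So $D_*t_*=0$ on homology.

\emph{The map $f$ is onto on homology.} The image of $t_*$ is an ideal of $H_*(\MSpin)$. By Proposition \ref{SW}, the quotient by this ideal is generated by one element in each of the degrees $4$, $6$ and $2^k-1$, $k\geq3$. These are the degrees of the polynomial generators of $H_*(ko)$. Since $D_*$ maps the quotient onto $H_*(ko)$, a dimension count gives $\operatorname{im}t_*=\ker D_*$. Hence $f_*$ is onto.

\emph{The map $f$ is onto on $Q_0$-homology.} By (B), the $Q_0$-homology of $H_*(\MSpin)$ has in each degree the same dimension as the rational homology. By the Bockstein spectral sequence it is therefore the ring $R/2R$. By Proposition \ref{pont}, the image of $t_*$ in it contains the ideal $(z_2,z_3,\ldots)$. The cokernel is thus a quotient of $\F[z_1]$, and $D_*$ maps it onto the $Q_0$-homology $\F[\zeta_1^4]$ of $H_*(ko)$. Again $\operatorname{im}t_*=\ker D_*$, and $f_*$ is onto.

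By Lemmas \ref{standard} and \ref{split}, $f^*$ is a split injection of $\A$-modules. So $f$ is onto on the $E_2$-terms of the Adams spectral sequences. By Lemma \ref{collapse} it is onto on the $E_\infty$-terms, and hence on the $2$-completed homotopy groups. The homotopy groups are finitely generated over $\Z_{(2)}$, so
$$\Omega_*\otimes\Z_{(2)}=\iota_*\pi_*(ko)+t_*\pi_*(\MSpin\wedge W).$$
The second summand is generated by twisted projective spaces, and lies in $\ker\alpha$ by \cite{LY,Hi}. Since $\alpha$ is injective on the first summand, the theorem follows.
\end{proof}

\section{Symmetric representatives}

\begin{proof}[Proof of Theorem \ref{generators}]
Let $I$ be the subgroup generated by the twisted projective spaces and by the products $Y_{n,b}\times N$, with $N$ spin and $(n,b)\neq(2,1),(3,2)$. Then $I\subseteq\cS_*\subseteq\ker\alpha$. By Theorems \ref{odd} and \ref{attwo}, the group $\ker\alpha/I$ vanishes after localization at every prime. Hence
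\begin{equation}\label{equal}
I=\cS_*=\ker\alpha.
\end{equation}
The two excluded manifolds also lie in $\ker\alpha$, since $\Sp(1)$ acts non-trivially on them by left multiplication on $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (3) implies (2), and (2) implies (1) by \cite{LY,Hi}. Assume (1). If $M$ bounds, it is bordant to $S^n$, on which $\SO(3)$ acts effectively. Otherwise (3) follows from \eqref{equal} and Proposition \ref{connected}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{circle}]
The condition is necessary by \cite{AH}. Suppose $\widehat A(M)=0$. If $\alpha(M)=0$, we apply \eqref{equal}. Otherwise $M$ has dimension $8k+1$ or $8k+2$. In these degrees $\pi_*(ko)$ consists of multiples of $\alpha(S^1)$, where $S^1$ has the non-bounding spin structure. Since $\alpha$ is onto, $\alpha(M)=\alpha(S^1\times N)$ for some closed spin manifold $N$. The circle acts freely on $S^1\times N$, and $[M]-[S^1\times N]\in\cS_*$ by \eqref{equal}.
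\end{proof}

\subsection*{Dimensions $10$ and $12$}
Let $M^{10}$ be the twisted $\HP^2$ over $S^2$ given by the non-trivial $\SO(3)$-bundle. By \eqref{vertical}, its total Stiefel--Whitney class is $(1+w_4)^3+w_2w_4(1+w_4)^2$, where $w_i=w_i(\xi)$. Hence $w_4(M)w_6(M)=w_2w_4^2\neq0$. This manifold represents a torsion class that does not bound even as an unoriented manifold.

Let $M^{12}$ be the twisted $\HP^2$ over $S^2\times S^2$ given by the line bundle of bidegree $(1,1)$. For $n=3$ and $m=1$, the coefficient of $c_1^2c_2^2$ in \eqref{snT} is $27-48$. So $s_3(M^{12})=\pm42$, which is twice an odd number. By Proposition \ref{milnor}, the numbers $s_3(Y_{3,b})$ are $0$, $-28$ and $-56$. Thus twisting is needed even modulo torsion.

\subsection*{Positive scalar curvature}
By \cite{GL}, a simply connected spin manifold of dimension at least $5$ can be obtained from any manifold spin bordant to it by surgeries of codimension at least $3$. If $\alpha=0$, Theorem \ref{main} lets us start from a connected $\SO(3)$-manifold. Therefore the Lawson--Yau metrics, followed by Gromov--Lawson surgeries, account for every manifold in Stolz's existence theorem \cite{St}.

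\subsection*{Larger groups}
For any compact connected Lie group, the classes of manifolds on each component of which it acts non-trivially form an ideal of $\Omega_*$. We have determined this ideal for the groups of rank one. Our method does not determine it for $\mathrm{SU}(3)$ or $\Sp(2)$, because the fibrewise group that it provides on a twisted $\HP^2$ is only $\SO(3)$.

\end{document}
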